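\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{nonum}{Theorem}
\newtheorem*{question}{Question}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf k}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cy}[1]{\mathbb Z_{#1}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
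\DeclareMathOperator{\Com}{Com}

\begin{document}

\title[Rank bounds for group actions]{Rank bounds for group actions on spaces with complete intersection cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite dimensional complex whose mod $p$ cohomology is the tensor product of an exterior algebra on $k$ odd classes and an evenly graded complete intersection, with generators and relations of degree at most $n$. We show that a finite group acting freely and homologically trivially on $X$ has $p$-rank at most $k$ if $p>4n$, and that this bound fails for every odd prime $p\leq n/2$. In particular, the rank conjecture holds for homologically trivial actions on products of arbitrarily many spheres, of either parity, once $p$ exceeds eight times the dimension of each factor.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:one}

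This paper is about the primes $p$ at which the classical bound for free torus actions remains true for finite groups. We write $\cy p$ for the cyclic group of order $p$, and $\rk_p(G)$ for the largest $r$ such that a finite group $G$ contains $(\cy p)^r$. An action is called \emph{homologically trivial} if it induces the identity on mod $p$ cohomology. We will consider the following spaces.

\begin{definition}\label{def:type}
Let $n\geq 1$. A space $X$ has \emph{type $(k,n)$ at $p$} if $H^*(X;\Fp)$ is finite dimensional and there is an isomorphism of graded algebras
$$H^*(X;\Fp)\cong\Lambda(v_1,\dots,v_k)\otimes \Fp[z_1,\dots,z_l]/(g_1,\dots,g_l).$$
Here the $v_i$ have odd degree, the $z_j$ have positive even degree, the $g_j$ are homogeneous and decomposable, and all of these degrees are at most $n$.
\end{definition}

The $g_j$ then form a regular sequence. Spheres, complex projective spaces, and complex flag and Stiefel manifolds are examples. Under products the numbers $k$ add, and $n$ does not increase. If a simply-connected finite complex has \emph{rational} cohomology of this form, then a torus acting freely on it has dimension at most $k$, by a theorem of Allday and Halperin \cite{AH}.

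\begin{question}
For which primes $p$ does every free, homologically trivial action of a finite group $G$ on a finite dimensional complex of type $(k,n)$ satisfy $\rk_p(G)\leq k$?
\end{question}

For products of spheres, all odd primes are expected to have this property (see \cite{AB,Hanke}).

\begin{conjecture}
If $p$ is odd and $(\cy p)^r$ acts freely on a product of spheres, exactly $k$ of which have odd dimension, then $r\leq k$.
\end{conjecture}

Products of spheres of equal dimension were treated by Carlsson \cite{Carlsson} for homologically trivial actions, and by Adem and Browder \cite{AB} in general. Okutan and Yal\c{c}{\i}n \cite{OY} bound $r$ by the number of factors when the dimensions are large compared with their differences. For $p=2$, that bound was recently proved in all dimensions by VandeBogert \cite{VandeBogert}. The closest earlier result to ours was obtained by means of tame homotopy theory.

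\begin{nonum}[Hanke \cite{Hanke}]
The conjecture holds for a product of spheres $X$ if $p>3\dim X$.
\end{nonum}

At any given prime, this covers only finitely many products. Our main result replaces the dimension of $X$ by the degrees of its generators and relations.

\begin{thma}
Let $G$ be a finite group, and let $X$ be a finite dimensional $G$-CW complex of type $(k,n)$ at $p$ with homologically trivial action. If $p>4n$, then
$$\rk_p(G)\leq k+\max_{x\in X}\,\rk_p(G_x).$$
In particular, $\rk_p(G)\leq k$ if the action is free.
\end{thma}

A condition linear in $n$ is necessary.

\begin{thmb}
Let $p$ be an odd prime with $p\leq n/2$, and let $k\geq 1$. Then $(\cy p)^{2k}$ acts smoothly, freely and homologically trivially on a closed, simply-connected manifold of type $(k,n)$ at $p$.
\end{thmb}

These two results locate the threshold in the Question to within a factor of $8$. For spheres we obtain the following.

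\begin{corollary}\label{cor:spheres}
Let $X=S^{a_1}\times\dots\times S^{a_k}\times S^{b_1}\times\dots\times S^{b_l}$, with the $a_i$ odd and the $b_j$ positive and even. Suppose that $p>4a_i$ and $p>8b_j$ for all $i,j$, and that $(\cy p)^r$ acts freely on $X$. If the action is homologically trivial, then $r\leq k$. In general, $r\leq k+(k+l)/(p-1)$.
\end{corollary}

\begin{remark}
We do not prove the whole Conjecture. Our argument gives no information about the primes $p\leq 4n$, and the exact bound in Corollary \ref{cor:spheres} requires homological triviality when $k+l\geq p-1$. We also leave the Question open for $n/2<p\leq 4n$.
\end{remark}

As in \cite{AH} and \cite{Hanke}, we count equations in a commutative model for the Borel construction. The difficulty is that such a model is available only in a range of degrees bounded by $p$, which may be a very small part of the dimension of $X$. We continue the model to all degrees as an $A_\infty$-algebra, and prove an estimate (Lemma \ref{lem:estimate}) showing that the higher operations impose no further equations.

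The paper is organized as follows. Section \ref{sec:two} introduces a weight filtration on the Borel cochains, and Section \ref{sec:three} constructs the commutative model in low weights. In Section \ref{sec:four} we show that each solution of its equations gives a character of the equivariant cohomology ring. Theorem A is deduced in Section \ref{sec:five}, and Theorem B is proved among the examples in Section \ref{sec:six}.

\section{The Borel construction}\label{sec:two}

In Sections \ref{sec:two}--\ref{sec:four}, $G=(\cy p)^r$ acts homologically trivially on a topological space $X$ of type $(k,n)$, and $p>4n$. Coefficients are taken in an algebraic closure $\bk$ of $\Fp$. Recall that
$$H^*(G)=\Lambda(x_1,\dots,x_r)\otimes\bk[u_1,\dots,u_r],\qquad |x_i|=1,\quad |u_i|=2,$$
where the $u_i$ are the Bocksteins of the $x_i$, regarded as coordinates on $G\otimes\bk$.

Fix an \emph{irrational} number $c>1$ such that
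\begin{equation}\label{eq:c}
(1+c)n<p/2.
\end{equation}
A \emph{weight} is a real number $\lambda=i+cj$, with integers $i,j\geq0$. The integer $|\lambda|:=i$ is well defined and additive, and a bounded set of weights is finite. A \emph{filtered} complex has an exhaustive increasing filtration $W_\lambda$ indexed by the weights, and we put $\gr_\lambda=W_\lambda/W_{<\lambda}$. A filtered map which is a quasi-isomorphism on $\gr_{\lambda'}$ for all $\lambda'<\lambda$ is a quasi-isomorphism on $W_{<\lambda}$.

Let $\cE$ be the Barratt--Eccles operad, without its part of arity zero. We need these facts from Berger and Fresse \cite{BF}.
\begin{enumerate}
\item $\cE(q)$ is a $\Sigma_q$-free resolution of $\bk$, and the degree zero part of $\cE$ is the associative operad.
\item The normalized cochains $N^*(-)$ of a simplicial set form an $\cE$-algebra, naturally, and this structure extends the cup product.
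\item $\cE$ has a diagonal, so a tensor product of $\cE$-algebras is an $\cE$-algebra. Its underlying dg algebra is the usual tensor product.
\end{enumerate}
Using singular cochains for $X$, define
$$D=(N^*(EG)\otimes N^*(X))^G,\qquad F_j=(N^*(EG)\otimes \tau^{\leq j}N^*(X))^G,$$
where $\tau^{\leq j}$ is the canonical truncation. Then $D$ is an $\cE$-algebra with cohomology ring $H^*_G(X)$, and its operations map $F_{j_1}\otimes\dots\otimes F_{j_q}$ into $F_{j_1+\dots+j_q}$. Since the action is homologically trivial, the cohomology ring of $\bigoplus_j F_j/F_{j-1}$ is
$$H:=H^*(G)\otimes H^*(X),$$
the $E_2$-page of the Borel spectral sequence.

We modify this filtration by a variant of Deligne's d\'ecalage \cite{Deligne}. For $0\neq a\in D^i$ let $\nu(a)=i+cj$, where $j$ is least with $a\in F_j$, and let $\nu(0)=-\infty$. Set
$$W_\lambda D^i=\{a\in D^i \mid \nu(a)\leq\lambda\text{ and }\nu(da)\leq\lambda\}.$$

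\begin{lemma}\label{lem:filtration}
The filtration $W$ makes $D$ a filtered $\cE$-algebra with $W_0D=\bk$. There is a ring isomorphism $H^*(\gr D)\cong H$, under which $H^i(G)\otimes H^j(X)$ has weight $i+(1+c)j$. In particular, $H^*(\gr_\lambda D)$ is concentrated in degree $|\lambda|$.
\end{lemma}

\begin{proof}
An operation $\omega\in\cE(q)$ has cohomological degree $\leq0$, so $\nu(\omega(a_1,\dots,a_q))\leq\sum\nu(a_i)$. Applying this also to each term in the Leibniz formula for $d(\omega(a_1,\dots,a_q))$ shows that the operations are filtered.

Let $\lambda=i+cj$. Since $c$ is irrational, $\gr_\lambda D$ vanishes outside degrees $i-1$ and $i$. Since $c>1$, we have
$$\gr_\lambda D^{i-1}=\frac{F_j^{i-1}}{F_j^{i-1}\cap d^{-1}F_{j-1}},\qquad
\gr_\lambda D^{i}=\frac{F_j^i\cap d^{-1}F_{j-1}}{F^i_{j-1}}.$$
Thus $\gr_\lambda D$ is the inclusion of the coboundaries into the cocycles of $F_j/F_{j-1}$ in degree $i$. This identification respects products, and the remaining statements follow.
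\end{proof}

Evaluation at base points is a map of $\cE$-algebras $D\to\bk$. Its kernel $\bar D$ has $W_{<1}\bar D=0$. The usual passage from $E_\infty$-algebras to commutative algebras in characteristic zero (see \cite[Part II]{KM}) can therefore be used below weight $p$.

\begin{lemma}\label{lem:strict}
There are maps of filtered non-unital dg algebras $\bar D\leftarrow M\to B$, with $B$ graded commutative, which are quasi-isomorphisms on $\gr_\lambda$ for all $\lambda<p$. The map $M\to B$ is surjective on each $W_\lambda$.
\end{lemma}

\begin{proof}
Regard $\cE$ and the commutative operad $\Com$ as monads. Let $M$ and $B$ be the normalized total complexes of the simplicial algebras
$$[s]\mapsto\cE\circ\cE^{\circ s}(\bar D),\qquad [s]\mapsto\Com\circ\,\cE^{\circ s}(\bar D),$$
filtered by total weight. The shuffle map makes them algebras over $\cE$ and $\Com$, respectively. The augmentation $M\to\bar D$ is a filtered chain homotopy equivalence, by the extra degeneracy, and $\cE\to\Com$ induces the surjection $M\to B$.

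These constructions commute with $\gr$, as one sees by splitting the filtrations of the underlying vector spaces. All weights which occur are at least $1$, so a weight $\lambda<p$ involves only tensor powers $V^{\otimes q}$ with $q<p$. For these, $\bk[\Sigma_q]$ is semisimple and $\cE(q)\otimes_{\Sigma_q}V^{\otimes q}\to(V^{\otimes q})_{\Sigma_q}$ is a quasi-isomorphism. Hence $\gr_\lambda M\to\gr_\lambda B$ is a quasi-isomorphism in each simplicial degree, and so on total complexes.
\end{proof}

\section{A commutative model in low weights}\label{sec:three}

Let $S$ be the free graded commutative algebra on the following generators.
$$\begin{array}{c|ccccc}
 & x_i & u_i & v_i & z_j & y_j\\ \hline
\text{degree} & 1 & 2 & |v_i| & |z_j| & |g_j|-1\\
\text{weight} & 1 & 2 & (1+c)|v_i| & (1+c)|z_j| & (1+c)|g_j|
\end{array}$$
By \eqref{eq:c}, \emph{every generator has weight in the interval $[1,p/2)$}. Let $\partial$ be the derivation with $\partial y_j=g_j$ which kills the other generators. It preserves weight. Since the $g_j$ form a regular sequence, the map $\pi\colon(S,\partial)\to H$ which kills the $y_j$ is a quasi-isomorphism. A monomial of weight $\lambda$ containing $t$ of the $y_j$ has degree $|\lambda|-t$.

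We describe $A_\infty$-algebras by words $[a_1|\cdots|a_q]$ in the tensor coalgebra, and omit suspensions from the notation. The number $q$ is the \emph{arity}, and the weight of a word is the sum of the weights of its letters. An $A_\infty$-structure on $S$ is a map $m=(m_q)$ from words to $S$ satisfying $m\hat m=0$, where $\hat m$ is the associated coderivation. A morphism to $D$ is a map $f=(f_q)$ satisfying $f\hat m=m_D\hat f$, where $\hat f$ is the associated coalgebra map. Our structures and morphisms are filtered and strictly unital. Their values on words containing the letter $1$ are thus prescribed, and the equations hold automatically on such words. We say that they are defined \emph{below weight $\lambda$} if they are given, and satisfy the equations, on the words of weight $<\lambda$.

The next construction follows the filtered models of Halperin and Stasheff \cite{HS}.

\begin{proposition}\label{prop:model}
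There is a derivation $Q$ of $S$ of degree $1$, with $Q^2=0$, such that $Q-\partial$ strictly lowers weight. Moreover, there is an $A_\infty$-morphism $f\colon(S,Q)\to D$, defined below weight $p$, such that $\gr f_1$ induces $\pi$ in cohomology.
\end{proposition}

\begin{proof}
We first construct $Q$ and a filtered dg algebra map $\psi$ from the augmentation ideal $S^+$ to $B$, by induction on the weights of the generators. Let $e$ be a generator of weight $\lambda$. By induction $\gr\psi$ induces $\pi$ below weight $\lambda$, so $\psi$ is a quasi-isomorphism on $W_{<\lambda}$. Choose $\beta\in W_\lambda B$ of degree $|e|$ with $d\beta\equiv\psi(\partial e)$ modulo $W_{<\lambda}B$. If $\partial e=0$, choose it to represent $\pi(e)$.

The pair $(Q\partial e,\ \psi(\partial e)-d\beta)$ is a cocycle in the acyclic cone of $W_{<\lambda}\psi$. Hence there are $a\in W_{<\lambda}S^+$ and $\beta'\in W_{<\lambda}B$ with
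$$Qa=Q\partial e,\qquad \psi(\partial e)-d\beta=\psi(a)+d\beta'.$$
We set $Qe=\partial e-a$ and $\psi(e)=\beta+\beta'$.

Next we lift $\psi$ along $M\to B$ to an $A_\infty$-morphism, by induction on the weight $\lambda<p$ of a word. The words of weight $\lambda$ in $S^+$ form a complex under the bar differential of $(S,\partial)$. For any linear lift, the error in the morphism equation is a cocycle in the complex of maps from these words to $\ker(W_\lambda M\to W_\lambda B)$. This kernel is acyclic by Lemma \ref{lem:strict}, so the error can be removed. Finally, compose with $M\to\bar D$ and adjoin units.
\end{proof}

The degree of a monomial never exceeds its weight, so $Qx_i=Qu_i=0$. Also $f_1(u_i)$ is a cocycle of degree $2$ in $W_2D$. It therefore lies in $F_0$, and represents the image of $u_i\in H^2(G)$ in $H^2_G(X)$.

Let $P=\bk[u_1,\dots,u_r,z_1,\dots,z_l]$ be the quotient of $S$ by its odd generators. For an odd generator $e$, let $q_e\in P$ be the image of $Qe$. Let $I$ be the ideal generated by the $q_e$, and let $Z\subseteq\bk^{r+l}$ be its zero set.

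\begin{lemma}\label{lem:count}
The projection $Z\to G\otimes\bk$ given by the $u_i$ is finite, and its image has dimension at least $r-k$.
\end{lemma}

\begin{proof}
A monomial in $P$ with the same degree as $g_j$ and smaller weight must contain some $u_i$. Hence $q_{y_j}\equiv g_j$ modulo $(u_1,\dots,u_r)$, and $P/I$ is finite over $\bk[u_1,\dots,u_r]$ by the graded Nakayama lemma. Since $q_{x_i}=0$, the set $Z$ is defined by $k+l$ homogeneous equations of positive degree in $r+l$ variables. Thus $\dim Z\geq r-k$.
\end{proof}

The next lemma is needed because of the even generators $z_j$, which are not assumed to survive in the Borel spectral sequence.

\begin{lemma}\label{lem:linear}
Let $\zeta\in Z$, and let $\fm$ be the kernel of the evaluation $S\to P\to\bk$ at $\zeta$. Then $Q(\fm)\subseteq\fm$, and the induced map on $\fm/\fm^2$ is zero on the even part.
\end{lemma}

\begin{proof}
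The first statement holds because $q_e(\zeta)=0$ for each odd generator $e$. For such an $e$, the graded commutator $\theta=[\partial/\partial e,Q]$ is an even derivation which commutes with $Q$. It induces a derivation $\xi$ of $P$ with $\xi(u_i)=0$. The coefficient of $e$ in the image of $Qz_j$ in $\fm/\fm^2$ is $\xi(z_j)(\zeta)$, and we must show that this is zero.

For an odd generator $e'$, the polynomial $\xi(q_{e'})$ is the image of $Q(\theta e')$. Since $\theta e'$ is odd, this lies in $I$, and so $\xi(I)\subseteq I$. Now $\xi$ lowers weight by at least $1$. It follows that the operator $\exp(s\xi)=\sum_{i<p}s^i\xi^i/i!$ is multiplicative on products of total weight $<p$. In particular,
$$q_{e'}\bigl(u,\exp(s\xi)z\bigr)=\exp(s\xi)\,q_{e'}\in I[s].$$
Evaluating $(u,\exp(s\xi)z)$ at $\zeta$ gives a polynomial curve in a fibre of $Z\to G\otimes\bk$. This fibre is finite, so the curve is constant, and its linear coefficients $\xi(z_j)(\zeta)$ vanish.
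\end{proof}

\section{Characters of the equivariant cohomology}\label{sec:four}

We now show that the equations found below weight $p$ are the only ones.

\begin{theorem}\label{thm:character}
For every $\zeta\in Z$ there is a homomorphism of ungraded $\bk$-algebras $\chi\colon H^*_G(X)\to\bk$ with $\chi(u_i)=u_i(\zeta)$ for all $i$.
\end{theorem}

Fix $\zeta$ and $\fm$ as in Lemma \ref{lem:linear}. From now on $S$ and $D$ are graded only by parity, but $\gr S$ and $\gr D$ keep their integer gradings. Let $E\subset \fm$ be spanned by the odd generators and the elements $u_i-u_i(\zeta)$ and $z_j-z_j(\zeta)$. Then $S$ is free graded commutative on $E$. Let $Q_1$ be the derivation of $S$ which extends the linear part $E\to E$ of $Q$. By Lemma \ref{lem:linear}, it kills the even part of $E$, and so $Q_1^2=0$.

By row and column operations compatible with the filtration, we may choose a basis of $E$, adapted to the filtration and to parity, of the following kind. It contains disjoint pairs $(e_i,e_i')$, with $e_i$ odd and $Q_1e_i=e_i'$, and $Q_1$ kills all basis elements other than the $e_i$. \emph{Monomials} will now mean monomials in this basis. Their weights split the given filtration of $S$. We use them to identify $S$ with $\gr S$, so that the weight preserving part of $Q$ is again $\partial$.

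Let $\mu$ denote the product of $S$, viewed as a map on words of arity two. Let $\cB$ be the span of the non-empty words in non-constant monomials, and let $b=\hat\mu$ be the bar differential. A subspace of $\cB$ is \emph{homogeneous} if it is graded by arity and by the total exponent of each basis element of $E$.

\begin{lemma}\label{lem:split}
There is a decomposition $\cB=T\oplus bL\oplus L$ into homogeneous subspaces such that:
\begin{enumerate}
\item $T$ lies in the span of the words whose letters all belong to $E$;
\item $b$ is injective on $L$, so $L$ lies in arities $\geq2$;
\item $\hat Q_1(L)\subseteq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Q_1=\sum_i\kappa_i$, where $\kappa_i=e_i'\,\partial/\partial e_i$. The operators $\hat\kappa_i$ on $\cB$ have square zero, and anticommute with each other and with $b$. Fix the combined exponent $\alpha_i$ of each pair $(e_i,e_i')$, and the exponent of each unpaired basis element. This selects a finite dimensional summand $C$ of $(\cB,b)$. It is a complex of modules over the exterior algebra $R$ on the $\hat\kappa_i$ with $\alpha_i>0$, and the other $\hat\kappa_i$ act on it as zero.

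The part of exponent $\alpha_i>0$ in $(\Lambda(e_i)\otimes\bk[e_i'])^{\otimes q}$ is an exact strand of a Koszul complex, and hence is free over $\Lambda(\hat\kappa_i)$. Taking tensor products, we see that the corresponding part of $S^{\otimes q}$ is free over $R$. The splitting $S=\bk\oplus\fm$ is preserved by the $\kappa_i$, so every term of $C$ is projective over $R$.

The homology of the bar complex is $\Tor^S(\bk,\bk)$. Under the shuffle product, this is the tensor product of a divided power algebra for each odd basis element and an exterior algebra for each even one. It is represented by words with letters in $E$. For a pair $(e_i,e_i')$, the part of exponent $\alpha_i>0$ has a basis consisting of $[e_i|\cdots|e_i]$ and its image under $\hat\kappa_i$. Thus the homology of $C$ is free over $R$.

A bounded complex of projective modules with projective homology splits as its homology, its boundaries, and a complement to its cycles. All the maps involved are homogeneous for the individual exponents, so the splitting may be chosen homogeneous. Summing over all $C$ gives $T$, $bL$ and $L$.
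\end{proof}

We extend the model of Proposition \ref{prop:model} by an induction like that of Kadeishvili \cite{Kadeishvili}, normalizing it on $L$ at each step.

\begin{lemma}\label{lem:extend}
There is an $A_\infty$-structure $m$ on $S$, equal to $\mu+Q$ below weight $p$, and an extension of $f$ to an $A_\infty$-morphism $(S,m)\to D$, such that:
\begin{enumerate}
\item the weight preserving part of $m$ is $\mu+\partial$;
\item $\gr f$ respects the integer gradings, and $\gr f_1$ induces $\pi$;
\item $m-\mu$ vanishes on $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
These conditions hold below weight $p$. Suppose that $m$ and $f$ have been constructed below a weight $\lambda\geq p$. Give the weight $\lambda$ part $\cB_\lambda$ the differential $b+\hat\partial$. On $\cB_\lambda$ we must choose $m=\mu+\partial+m'$ and $f$, where
$$m'\colon\cB_\lambda\to W_{<\lambda}S,\qquad f\colon\cB_\lambda\to W_\lambda D.$$
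Let $K$ be the cone of $f_1\colon(W_{<\lambda}S,m_1)\to W_\lambda D$, and let $\delta$ be the differential of $\Hom(\cB_\lambda,K)$. Proper subwords have smaller weight, so the equations to be solved take the form
\begin{equation}\label{eq:obstruction}
\delta(m',f)=o.
\end{equation}
Here $o$ is, up to signs, the pair of errors $o_1=m\hat m$ and $o_2=f\hat m-m_D\hat f$ obtained by setting $m'=0$ and $f=0$ on $\cB_\lambda$. It is a cocycle: the identities $\hat m\hat m^2=\hat m^2\hat m$ and $\hat m_D^2=0$ give
$$m_1o_1=o_1(b+\hat\partial),\qquad d\,o_2+o_2(b+\hat\partial)=f_1o_1.$$

By induction, the projection $K\to\gr_\lambda D$ is a surjective quasi-isomorphism. So any solution of the projected equation lifts to a solution of \eqref{eq:obstruction}. The projection $\bar o$ of $o$ sends a word to a signed sum of products $\gr f(\sigma')\cdot\gr f(\sigma'')$, over its splittings into two non-empty words. If the word has arity $q$ and contains $t$ factors $y_j$, this sum has degree $|\lambda|+2-q-t$. The homology of $\cB_\lambda$ is graded by $q+t$, so by Lemma \ref{lem:filtration} we need only evaluate $\bar o$ on cycles with $q+t=2$.

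Such a cycle has the form $\sum[a|a']+[a'']$, where $a$ and $a'$ contain no $y_j$ and $\sum\pm aa'=\partial a''$. Its image under $\bar o$ has the cohomology class $\pi(\sum\pm aa')=0$. Thus $\bar o$ induces zero in homology, and is a coboundary since $\bk$ is a field. Choose a solution of the projected equation respecting the integer gradings, and lift it.

Every monomial of weight $\lambda\geq p$ is a product $aa'$ of non-constant monomials. If it contains no $y_j$, the equation on $[a|a']$ says that $\gr f_1(aa')$ is cohomologous to $\gr f_1(a)\cdot\gr f_1(a')$. Hence (ii) holds in weight $\lambda$.

For (iii), we may alter the solution by the coboundary of a map $\gamma\colon\cB_\lambda\to W_{<\lambda}S$. This leaves $\gr f$ unchanged, and changes $m'$ by $\pm m_1\gamma\pm\gamma(b+\hat\partial)$. If $\eta\in L_\lambda$ is non-zero and its component of least arity is $\eta_q$, then $(b+\hat\partial)\eta$ has the component $b\eta_q\notin L$ in arity $q-1$. So $b+\hat\partial$ is injective on $L_\lambda$, and its image meets $L_\lambda$ in zero. We may therefore take $\gamma=0$ on $L_\lambda$, and prescribe $\gamma(b+\hat\partial)$ on $L_\lambda$ so as to cancel $m'$.
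\end{proof}

Define the \emph{height} of a monomial $a$, with $\ell$ factors and weight $\lambda$, and the height of a word, by
$$h(a)=\ell-\frac{2\lambda}{p},\qquad h([a_1|\cdots|a_q])=\sum_{i=1}^q h(a_i)-q.$$
Since the generators have weight less than $p/2$, we have
\begin{equation}\label{eq:positive}
h(1)=0,\qquad h(a)>0\ \text{ for every non-constant monomial }a.
\end{equation}
The map $\mu$ raises height by exactly $2$, and $b$ raises it by exactly $1$. Put
$$\Pi=m-\mu-Q_1.$$
By strict unitality, $\Pi$ vanishes on words containing the letter $1$.

\begin{lemma}\label{lem:estimate}
For every word $\sigma$, the element $\Pi(\sigma)$ is a linear combination of monomials of height at least $h(\sigma)+2$.
\end{lemma}

\begin{proof}
We use upward induction on the weight $\lambda$. For fixed $\lambda$ we use downward induction on the arity, which is at most $\lambda$. The height of a word depends only on its arity and exponents. It is therefore enough to treat a homogeneous element $\sigma$ of $L$, $T$ or $bL$. On $L$ we have $\Pi=0$, by Lemma \ref{lem:extend}(iii).

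If $\sigma\in T$, then $h(\sigma)=-2\lambda/p$. For $\lambda\geq p$ the claim follows from \eqref{eq:positive}. For $\lambda<p$ we have $\Pi=Q-Q_1$, which is zero unless $\sigma$ is a single letter in $E$. In that case $\Pi(\sigma)$ is a combination of monomials with at least two factors and weight at most $\lambda$. These have height at least $2-2\lambda/p$.

Finally let $\sigma=b\eta$, with $\eta\in L$ homogeneous. Both $m$ and $\mu+Q_1$ are $A_\infty$-structures, so
$$(\mu+Q_1)\hat\Pi+\Pi(b+\hat Q_1)+\Pi\hat\Pi=0.$$
Evaluate this on $\eta$. Since $\eta$ and $\hat Q_1\eta$ lie in $L$, the two terms $Q_1\Pi(\eta)$ and $\Pi(\hat Q_1\eta)$ vanish. We are left with
\begin{equation}\label{eq:recursion}
\Pi(\sigma)=-\mu\hat\Pi(\eta)-\Pi\hat\Pi(\eta).
\end{equation}
As $\Pi(\eta)=0$, the element $\hat\Pi(\eta)$ is obtained by applying $\Pi$ to proper subwords, which have smaller weight. By induction, it is a combination of words of height at least $h(\eta)+1=h(\sigma)$. Each of these words either has weight less than $\lambda$, or occurs in $\hat\partial\eta$ and has arity greater than that of $\sigma$. The inductive hypothesis applies in both cases. Hence both terms on the right of \eqref{eq:recursion} have height at least $h(\sigma)+2$.
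\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:character}]
By Lemma \ref{lem:extend}(ii), $f_1$ is a quasi-isomorphism. It identifies $H^*_G(X)$ with the homology of $(S,m_1)$, with the product induced by $m_2$. Let $\chi\colon S\to\bk$ be evaluation at $\zeta$, which takes the constant term.

The image of $Q_1$ lies in $\fm$. If $a$ and $a'$ are non-constant monomials, Lemma \ref{lem:estimate} shows that $\Pi([a])$ has height at least $h(a)+1$, and that $\Pi([a|a'])$ has height at least $h(a)+h(a')$. By \eqref{eq:positive}, neither has a constant term. Thus $\chi m_1=0$, and $\chi$ is multiplicative for $m_2$. It therefore induces a homomorphism $H^*_G(X)\to\bk$, which takes the class of $f_1(u_i)$ to $u_i(\zeta)$.
\end{proof}

\section{The proof of Theorem A}\label{sec:five}

It remains to compare characters with isotropy subgroups. This step is the standard argument of Quillen \cite{Quillen}.

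\begin{proof}[The proof of Theorem A]
We may replace $G$ by a subgroup $(\cy p)^r$ of maximal rank. Let
$$V=\bigcup_{x\in X}G_x\otimes\bk\ \subseteq\ G\otimes\bk,$$
a finite union of linear subspaces. A polynomial $\phi\in\bk[u_1,\dots,u_r]$ which vanishes on $V$ restricts to zero in $H^*(G_x)$ for every $x$. It therefore annihilates $H^*_G(X^{(i)},X^{(i-1)})$ for all $i$. Since $X$ is finite dimensional, the image of $\phi$ in $H^*_G(X)$ is nilpotent.

By Theorem \ref{thm:character}, $\phi$ vanishes on the image of $Z\to G\otimes\bk$. Hence this image is contained in $V$, and Lemma \ref{lem:count} gives
$$\max_{x\in X}\,\rk_p(G_x)=\dim V\geq r-k.\qedhere$$
\end{proof}

\begin{proof}[The proof of Corollary \ref{cor:spheres}]
The space $X$ has type $(k,n)$, where $n$ is the largest of the numbers $a_i$ and $2b_j$. No cell structure is needed for a free action: $H^*_G(X)$ is the cohomology of the manifold $X/G$, so the $u_i$ are nilpotent. For a homologically trivial action, Theorem \ref{thm:character} and Lemma \ref{lem:count} then give $r\leq k$.

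In general, let $G_0$ be the kernel of the action on the indecomposables of $H^*(X;\mathbb Q)$, a vector space of dimension $k+l$. The non-trivial irreducible rational representations of $G=(\cy p)^r$ have dimension $p-1$ and kernel of index $p$. Hence $G/G_0$ has rank at most $(k+l)/(p-1)$. An element of $G_0$ acts on $H^*(X;\mathbb Q)$ unipotently and with finite order, and so acts trivially. Since $H^*(X;\mathbb Z)$ is torsion free, the action of $G_0$ is homologically trivial, and $G_0$ has rank at most $k$.
\end{proof}

\section{Some Examples}\label{sec:six}

We begin with a family of homogeneous spaces for which the bound in Theorem A is attained.

\begin{example}
Let $X=U(m)/(U(m_1)\times\dots\times U(m_s))$, where $m'=\sum m_i\leq m$. Its cohomology is the tensor product of the cohomology of the flag manifold $U(m')/\prod U(m_i)$ with an exterior algebra on classes of degrees $2m'+1,2m'+3,\dots,2m-1$. Thus $X$ has type $(m-m',2m)$ at every prime. The diagonal torus of the complementary block $U(m-m')$ acts freely by right multiplication. For $p>8m$, the largest $p$-rank of a finite group acting freely and homologically trivially on $X$ is therefore exactly $m-m'$. For the same primes, the largest $p$-rank for $X^N$ is $N(m-m')$, for every $N\geq1$.
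\end{example}

The examples for small primes come from the classical projective representation of $\cy p\times\cy p$.

\begin{proof}[The proof of Theorem B]
Let $\omega=e^{2\pi i/p}$. The matrix $\operatorname{diag}(1,\omega,\dots,\omega^{p-1})$ and the cyclic permutation matrix generate an extraspecial subgroup of $U(p)$, whose image in $PU(p)$ is $G=\cy p\times\cy p$. Every non-scalar element of this subgroup is conjugate to $\omega$ times itself, and so has $p$ distinct eigenvalues. It follows that a non-trivial element of $G$ fixes no non-zero tangent vector of $\CP^{p-1}$.

Hence $G$ acts freely on the unit tangent bundle $Y$ of $\CP^{p-1}$. The action extends to the connected group $PU(p)$, so it is homologically trivial. The manifold $Y$ is simply-connected, since it is an $S^{2p-3}$-bundle over $\CP^{p-1}$. The Euler class is $p$ times a generator, and the Gysin sequence gives
$$H^*(Y;\Fp)\cong\Lambda(v)\otimes\Fp[z]/(z^p),\qquad |v|=2p-3,\quad |z|=2.$$
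So $Y$ has type $(1,2p)$ at $p$. The product $Y^k$ has type $(k,n)$ for every $n\geq2p$, and $G^k=(\cy p)^{2k}$ acts on it as required.
\end{proof}

\begin{remark}
The derivation $\partial/\partial z$ preserves the ideal $(z^p)$ but does not vanish at its zero. This is the behaviour which Lemma \ref{lem:linear} excludes for $p>4n$. Products of spheres have only quadratic relations, so these examples do not contradict the Conjecture.
\end{remark}

\end{document}
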